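\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\clW}{\overline{\mathcal W}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
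\DeclareMathOperator{\avg}{avg}

\title[Convex singular control and the classical Skorokhod problem]{Convex singular control and the classical Skorokhod problem: continuity and characterization of optimal controls in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discounted convex singular control problems for multidimensional diffusions. The control may have any dimension and any coercive sublinear cost, the drift is affine or convex, and the volatility is affine and possibly degenerate. We prove that the optimal control never jumps after time zero, and that it is the unique solution of a Skorokhod problem with continuous paths. If the gradient constraint is smooth, as it is for one-dimensional controls and for the Euclidean cost, the domain of that problem is the whole closure of the waiting region. This removes the jumps from the characterizations of Kruk and of Dianetti and Ferrari, and also removes the sign conditions on mixed derivatives required in the latter. An example shows that the last statement about the domain fails for general norms.
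\end{abstract}

\maketitle

\section{Introduction}

Consider an $\R^d$-valued state process
\begin{equation}\label{eq:sde}
dX^{x;v}_t=b(X^{x;v}_t)\,dt+\sigma(X^{x;v}_t)\,dW_t+dv_t,\qquad X^{x;v}_{0-}=x,
\end{equation}
where $W$ is an $n$-dimensional Brownian motion and the control $v$ is an $\R^d$-valued process of locally bounded variation. A displacement $z$ costs $c(z)$, where $c$ is sublinear and equals $+\infty$ in the directions that are not available. The controller minimizes
\begin{equation}\label{eq:cost}
J(x;v):=\E\bigg[\int_0^\infty e^{-\rho t}h(X^{x;v}_t)\,dt+\int_{[0,\infty)}e^{-\rho t}c(dv_t)\bigg]
\end{equation}
for a convex running cost $h$. The value function $V$ solves the Hamilton--Jacobi--Bellman (HJB) equation
\[
\max\{\rho V-\cL V-h,\ g(DV)-1\}=0,\qquad g(q):=\max\{-q\cdot z\,|\,c(z)\le1\},
\]
where $\cL$ is the generator of the uncontrolled diffusion. One expects the optimal state to jump at time zero to the closure of the waiting region $\cW:=\{g(DV)<1\}$, and to be a reflected diffusion with continuous paths from then on. This paper determines in what form that expectation is correct.

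\subsection{The characterization problem}
The classical constructions of reflected diffusions \cite{DI,LS} need some regularity of the domain and of the direction of reflection. Here both are produced by the optimization. Soner and Shreve \cite{SS} proved the required regularity for planar Brownian motion with the Euclidean cost, and in \cite{ShS} they treated Brownian motion in any dimension controlled in a single direction. For the Euclidean cost in any dimension, Kruk \cite{Kruk} avoided the regularity question. He showed that the optimal control solves a \emph{modified} Skorokhod problem, in which the state may jump along segments of $\partial\cW$ parallel to the direction of reflection. A finite-horizon version is given in \cite{BK}.

The work closest to ours is that of Dianetti and Ferrari \cite{DF}, who obtained Kruk's characterization for interconnected dynamics. In their main theorem the control acts on the first coordinate only, the noise is nondegenerate on the state space, and $b^i_{x_1}$, $b^i_{x_1x_i}$ and $h_{x_1x_i}$ have prescribed signs. Their conclusion also allows jumps at positive times. Two questions remain: whether such jumps ever occur, and whether a characterization holds for multidimensional controls with general linear dynamics.

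\subsection{Our result and methodology}
Theorem \ref{thm:main} answers both questions. Let $\cN$ be the set of states from which every nonzero jump is strictly suboptimal; it lies between $\cW$ and $\clW$. For every cost $c$, the optimal control consists of an initial jump into $\cN$, followed by the unique solution of the classical Skorokhod problem in $\cN$. No ellipticity and no sign condition on mixed derivatives is needed. If $g$ is of class $C^3$ on $\{g>0\}$, then $\cN=\clW$. Thus the classical Skorokhod problem in $\clW$ is well posed, and gives the optimal control, in the setting of the main theorem of \cite{DF} and for the Euclidean cost in every dimension. For general norms $\cN$ need not be closed, even for planar Brownian motion with $h(x)=|x|^2$.

We work directly with the optimal trajectory and do not approximate $\cW$ by smooth domains. Along an optimal jump $V$ is affine, while the value that the HJB equation assigns to the second-order term is strictly concave. A second difference of $V$ along the jump is therefore a nonnegative function which vanishes quadratically, and which is strictly superharmonic where the state waits. Hopf's lemma makes these properties incompatible. We apply it at a scale chosen along the trajectory just before the supposed jump. To prove $\cN=\clW$, we perturb the direction of the optimal control. This shows that $1-g(DV)$ is a strict subsolution in $\cW$ near any point of $\clW\setminus\cN$, which contradicts its rate of decay there.

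\subsection{Related literature}
Two-dimensional models are analysed in \cite{BR,CH,FFS}, among others. For costs that are additive in the coordinate directions, the regularity of the free boundary is studied in \cite{WCM}. Recently, Chen and Qian \cite{CQ} proved $C^{2,\alpha}$ regularity for a portfolio problem with such costs and a positive definite covariance matrix. Their result holds away from corner points in any dimension, and at the corners for two assets. Calvia, Cannerozzi and Ferrari \cite{CCF} characterize optimal policies in ergodic problems with one controlled coordinate and an uncontrolled factor. We prove no smoothness of the free boundary. On the other hand, our characterization in $\cN$ includes corners, curved constraints and degenerate noise in all dimensions.

Several of our tools have known origins. The idea of treating $|DV|^2$ as the solution of an obstacle problem is due to \cite{SS}. The last step of Section \ref{sec:smooth} is a probabilistic form of the nondegeneracy estimate for that problem \cite{Caf}. Smooth fit is used to exclude jumps of planar optimal stopping boundaries in \cite{DeA,Pes}. Verification by mollification is standard \cite{FS}, as are the existence and semiconcavity arguments of the appendix (compare \cite{DF,MT}).

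\subsection{Outline of the paper}
Section \ref{sec:main} contains the assumptions and the main theorem. General costs are treated in Section \ref{sec:general}, and smooth constraints in Section \ref{sec:smooth}. Section \ref{sec:examples} gives the counterexample and some applications. Appendix \ref{app} proves the basic properties of $V$.

\subsection{Notation}
Matrices carry the Frobenius norm, $B_r(x)$ is an open ball, $B_r:=B_r(0)$, and $[x,y]$ is a segment. We set $a:=\sigma\sigma^\top$, so that $\cL=b\cdot D+\frac12\tr(aD^2)$. The symbol $\avg_\zeta$ denotes the average over the unit sphere of $\R^n$. Constants $C$ may change from line to line.

\section{Problem formulation and main result}\label{sec:main}

\subsection{Singular control and Skorokhod problem}
Let $(\cF_t)$ be the augmented filtration of $W$; larger filtrations are discussed in Remark \ref{rem:filtration}. A \emph{control} is an adapted c\`adl\`ag process $v$ of locally bounded variation, with $v_{0-}=0$, such that
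\[
\xi_t:=\int_{[0,t]}c\Big(\frac{dv}{d|v|}\Big)\,d|v|<\infty\qquad\text{for all }t\ge0.
\]
The measure $c(dv)$ in \eqref{eq:cost} is $d\xi$. We write $dv=\gamma\,d\xi$, where $c(\gamma)=1$. Jensen's inequality gives $c(v_t)\le\xi_t$. The value function $V(x):=\inf_vJ(x;v)$ will be of class $C^1$. Define
\[
\Lambda(x,z):=V(x+z)+c(z)-V(x)\ge0,\qquad Z(x):=\{z\,|\,\Lambda(x,z)=0\},
\]
and
\[
\cW:=\{x\,|\,g(DV(x))<1\},\qquad \cN:=\{x\,|\,Z(x)=\{0\}\}.
\]
The inequality $\Lambda\ge0$ implies $g(DV)\le1$. The directions of reflection at $x$ are the elements of
\[
\Gamma(x):=\{\gamma\,|\,c(\gamma)=1,\ DV(x)\cdot\gamma=-1\}.
\]
This set is empty for $x\in\cW$. On $\partial\cW$ it equals $\{-DV(x)\}$ for the Euclidean cost, and $\{-V_{x_1}(x)e_1\}$ in the setting of \cite{DF}.

\begin{definition}\label{def:sk}
Let $\mathcal O$ be $\cN$ or $\clW$, and let $x\in\mathcal O$. A control $v$ solves the \emph{classical Skorokhod problem in $\mathcal O$ starting at $x$} if, almost surely:
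\begin{enumerate}
\item $v$ is continuous and $v_0=0$;
\item $X^{x;v}_t\in\mathcal O$ for all $t\ge0$;
\item $X^{x;v}_t\in\partial\cW$ and $\gamma_t\in\Gamma(X^{x;v}_t)$ for $d\xi$-a.e.\ $t$.
\end{enumerate}
\end{definition}

\subsection{Assumptions and main result}
The following conditions are in force throughout.

\begin{assumption}\label{ass}
There are constants $p\ge2$ and $c_0,\kappa,C>0$ such that:
\begin{enumerate}
\item\label{a:c} The cost $c:\R^d\to[0,\infty]$ is lower semicontinuous, convex and positively homogeneous, with $c(0)=0$ and $c(z)\ge c_0|z|$. We denote by $E$ the linear span of $\{c<\infty\}$, and by $\Pi$ the orthogonal projection onto $E$.
\item\label{a:coef} The volatility $\sigma:\R^d\to\R^{d\times n}$ is affine, with Lipschitz constant $L_\sigma$. The drift $b$ is $C^1$, with Lipschitz constant $L_b$, and $Db$ is Lipschitz.
\item\label{a:h} The function $h$ is $C^2$, convex and nonnegative. For all $x\in\R^d$ and $z\in E\setminus\{0\}$,
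\[
h(x)\ge\kappa|\Pi x|^p-C,\qquad |D^2h(x)|\le C(1+|x|^{p-2}),\qquad z\cdot D^2h(x)z>0.
\]
\item\label{a:conv} There is $d_0\le d$ with $E\subset\R^{d_0}\times\{0\}$ and with the following properties. For $i\le d_0$, the function $b^i$ and the $i$-th row of $\sigma$ are affine functions of $(x_1,\dots,x_{d_0})$. For $i>d_0$, they depend only on $(x_1,\dots,x_{d_0},x_i)$, the function $b^i$ is convex, and $h_{x_i}\ge0$.
\item\label{a:rho} $\rho>2pL_b+p(2p-1)L_\sigma^2$.
\end{enumerate}
\end{assumption}

Condition \ref{a:conv} makes the problem convex. It holds with $d_0=d$ whenever $b$ is affine. The coercivity of $h$ and Condition \ref{a:rho} are used only for the next proposition, which is proved in Appendix \ref{app}. Set
\[
N^{x;v}_t:=\int_0^te^{-\rho s}h(X_s^{x;v})\,ds+\int_{[0,t]}e^{-\rho s}d\xi_s+e^{-\rho t}V(X_t^{x;v}).
\]

\begin{proposition}\label{prop:basic}
\begin{enumerate}
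\item $V$ is finite and convex, $DV$ is locally Lipschitz, and $|D^2V|\le C(1+|x|^p)$ a.e. Moreover, $V_{x_i}\ge0$ for $i>d_0$.
\item For every $x$ there is exactly one optimal control.
\item For every control $v$ and bounded stopping time $\tau$ we have $V(x)\le\E[N^{x;v}_\tau]$, with equality if $v$ is optimal. If $v$ is optimal and $\tau$ is any stopping time, then on $\{\tau<\infty\}$, conditionally on $\cF_\tau$, the control $v_{\tau+\cdot}-v_\tau$ is optimal for $X^{x;v}_\tau$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:main}
We have $\cW\subset\cN\subset\clW$, and the following statements hold.
\begin{enumerate}
\item\label{c:in} If $x\in\cN$, the optimal control is the unique solution of the classical Skorokhod problem in $\cN$ starting at $x$.
\item\label{c:out} For every $x\in\R^d$ there is a unique $\pi(x)\in\cN$ with $\pi(x)-x\in Z(x)$. The optimal control for $x$ is $\pi(x)-x+w$, where $w$ is the solution in Claim \ref{c:in} starting at $\pi(x)$. In particular, it has no jumps on $(0,\infty)$.
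\item\label{c:smooth} If $x\in\clW$ and $g$ is $C^3$ near $DV(x)$, then $x\in\cN$. Hence, if $g$ is $C^3$ on $\{g>0\}$, Claims \ref{c:in} and \ref{c:out} hold with $\cN=\clW$. In this case $\pi$ is continuous.
\item\label{c:counter} Let $d=n=2$, $b=0$, $\sigma=I$, $h(x)=|x|^2$ and $\rho>0$. There is a norm $c$ for which $\cN\ne\clW$, so that the optimal control for some $x\in\clW$ begins with a jump.
\end{enumerate}
\end{theorem}

The proof of Claims \ref{c:in} and \ref{c:out} has three steps.
\begin{itemize}
\item[Step a.] We characterize the optimal control, allowing for jumps.
\item[Step b.] We prove an estimate of Hopf type near the starting point of a jump.
\item[Step c.] We use this estimate to exclude jumps at positive times.
\end{itemize}
Claim \ref{c:smooth} is proved in Section \ref{sec:smooth}, and Claim \ref{c:counter} in Subsection \ref{sec:counter}.

\section{Proof of Theorem \ref{thm:main} for a general cost of control}\label{sec:general}

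\subsection{Step a: The set $\cN$ and a first characterization}
Define
\[
j(x):=\max_{z\in Z(x)}c(z),\qquad f:=\rho V-h-b\cdot DV.
\]
The function $f$ is locally Lipschitz. For $z\in Z(x)$ we have $c_0|z|\le c(z)=V(x)-V(x+z)\le V(x)$. The set $\{\Lambda=0\}$ is closed because $c$ is lower semicontinuous. It follows that $j$ is well defined, locally bounded and upper semicontinuous. In particular, $\cN=\{j=0\}$ is a Borel set.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item Let $0\ne z\in Z(x)$. On $[x,x+z]$ the function $V$ is affine, $DV$ is constant with $DV\cdot z=-c(z)$, and $f$ is strictly concave.
\item $\cW\subset\cN\subset\clW$.
\item Let $v$ be optimal for $x$. Then $c(v_0)=j(x)$, the point $\pi(x):=x+v_0$ is the only element of $\cN\cap(x+Z(x))$, and $v-v_0$ is optimal for $\pi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $s\mapsto\Lambda(x,sz)$ is convex and nonnegative, and it vanishes at $0$ and $1$. Hence it vanishes on $[0,1]$, and $V$ is affine on the segment. The gradient of a convex $C^1$ function is constant on such a segment; call its value $\bar q$. Since $\bar q_i\ge0$ for $i>d_0$, the function $b\cdot\bar q$ is convex. Since $z\in E$, the function $h$ is strictly convex on the segment.

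(2) If $x\notin\cN$, part (1) gives $g(DV(x))=1$. Thus $\cW\subset\cN$. Now let $x\in\cN$ and $\eps\in(0,1/2)$, and let $z_\eps$ minimize $V(x+z)+(1-\eps)c(z)$. By subadditivity of $c$,
\[
V(x+z_\eps+z)+(1-\eps)c(z)\ge V(x+z_\eps)\qquad\text{for all }z.
\]
Therefore $g(DV(x+z_\eps))\le1-\eps$, and $x+z_\eps\in\cW$. Also $c(z_\eps)\le2V(x)$ and $\Lambda(x,z_\eps)\le\eps c(z_\eps)$. Every limit point of $z_\eps$ as $\eps\to0$ thus belongs to $Z(x)=\{0\}$.

(3) Proposition \ref{prop:basic}(3) with $\tau=0$ gives $v_0\in Z(x)$. Let $z\in Z(x)$, and let $w$ be optimal for $x+z$. Then $J(x;z+w)\le c(z)+V(x+z)=V(x)$. Hence $v=z+w$, and equality forces $c(v_0)=c(z)+c(w_0)$. It follows that $c(v_0)=j(x)$. In particular, a point belongs to $\cN$ exactly when its optimal control has no initial jump. So $x+z\in\cN$ if and only if $w_0=0$, that is, $z=v_0$.
\end{proof}

For an optimal pair $(X,v)$ starting at $x$, we shall often use the continuous process
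\[
\tX_t:=X_t-v_t=x+\int_0^tb(X_s)\,ds+\int_0^t\sigma(X_s)\,dW_s.
\]
Since $\int_{[0,\theta]}e^{-\rho t}d\xi_t\ge e^{-\rho\theta}c(v_\theta)$, Proposition \ref{prop:basic}(3) gives, for every bounded stopping time $\theta$,
\begin{equation}\label{eq:key}
0\le\E\big[e^{-\rho\theta}\Lambda(\tX_\theta,v_\theta)\big]\le V(x)-\E\bigg[\int_0^\theta e^{-\rho t}h(X_t)\,dt+e^{-\rho\theta}V(\tX_\theta)\bigg].
\end{equation}
A first consequence is a quantitative form of the HJB equation.

\begin{lemma}\label{lem:hjb}
At every $x\in B_R$ at which $DV$ is differentiable,
\[
0\le\tfrac12\tr(a(x)D^2V(x))-f(x)\le C_R\,j(x).
\]
\end{lemma}

\begin{proof}
For the lower bound, use Proposition \ref{prop:basic}(3) with $v=0$, stopping at time $t$ or on leaving $B_1(x)$. Expand $V$ to second order at $x$, divide by $t$ and let $t\downarrow0$.

For the upper bound, let $y=\pi(x)$, and use \eqref{eq:key} with
\[
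\theta=t\wedge\inf\{s\,|\,|X_s-y|+|\tX_s-x|\ge1\}.
\]
The process $\tX$ starts at $x$, and its coefficients tend to $b(y)$ and $\sigma(y)$ as $s\downarrow0$. The same expansion gives
\[
h(y)+b(y)\cdot DV(x)+\tfrac12\tr(a(y)D^2V(x))-\rho V(x)\le0.
\]
Replacing $y$ by $x$ changes the left side by at most $C_R|x-y|\le C_Rj(x)/c_0$.
\end{proof}

Let $V^\eps:=V*\chi_\eps$, where $\chi_\eps$ is a standard mollifier supported in $B_\eps$. The functions $a$ and $f$ are locally Lipschitz and $D^2V$ is locally bounded. So Lemma \ref{lem:hjb} yields, for every $x\in B_R$ and $\eps<1$,
\begin{equation}\label{eq:moll}
-C_R\eps\le\tfrac12\tr(a(x)D^2V^\eps(x))-f(x)\le C_R\Big(\eps+\sup_{B_\eps(x)}j\Big).
\end{equation}
This estimate passes to every affine subspace parallel to the noise. Fix $x\in B_R$ and $x'\in\R^d$, and write $x''=x'+\sigma(x)\zeta$ for $\zeta\in\R^n$. Use \eqref{eq:moll} at $x''$, let $\eps\to0$ in the sense of distributions in $\zeta$, and recall that $j$ is upper semicontinuous. For a.e.\ $\zeta$ with $x''\in B_R$ we obtain
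\begin{equation}\label{eq:slice}
-C_R|x''-x|\le\tfrac12\Delta_\zeta\big[V(x'+\sigma(x)\zeta)\big]-f(x)\le C_R\big(|x''-x|+j(x'')\big).
\end{equation}

\begin{proposition}\label{prop:verif}
Let $v$ be a control, let $X=X^{x;v}$, and let $\xi^c$ be the continuous part of $\xi$. Then $v$ is optimal for $x$ if and only if, almost surely:
\begin{enumerate}
\item $X_t\in\cN$ for a.e.\ $t$;
\item $\gamma_t\in\Gamma(X_t)$ for $d\xi^c$-a.e.\ $t$;
\item $v_t-v_{t-}\in Z(X_{t-})$ for all $t\ge0$.
\end{enumerate}
In this case, almost surely, $X_t\in\cN$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Suppose that (1) holds. By \eqref{eq:moll}, $h+\cL V^\eps-\rho V^\eps$ is locally bounded uniformly in $\eps$, and tends to zero at every point of $\cN$. Apply It\^o's formula to $e^{-\rho t}V^\eps(X_t)$ and let $\eps\to0$. This gives
\[
N_t^{x;v}=V(x)+A_t+\int_0^te^{-\rho s}DV(X_s)\cdot\sigma(X_s)\,dW_s,
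\]
where
\[
A_t:=\int_0^te^{-\rho s}\big(1+DV(X_s)\cdot\gamma_s\big)\,d\xi^c_s+\sum_{0\le s\le t}e^{-\rho s}\Lambda(X_{s-},v_s-v_{s-}).
\]
All terms in $A$ are nonnegative, and $A\equiv0$ is equivalent to (2) and (3). If $A\equiv0$, then $N^{x;v}$ is a nonnegative local martingale. Hence $\E[N_t^{x;v}]\le V(x)$, and $J(x;v)\le V(x)$ because $V\ge0$.

Conversely, let $v$ be optimal. Proposition \ref{prop:basic}(3) and Lemma \ref{lem:geom}(3) give $X_\tau\in\cN$ a.s.\ on $\{\tau<\infty\}$, for every stopping time $\tau$. By the optional section theorem, $X$ never leaves $\cN$. Moreover, $N^{x;v}$ is a martingale starting at $V(x)$. So $A$ is a nonnegative local martingale starting at zero, and it vanishes.
\end{proof}

\subsection{Step b: An estimate of Hopf type}
In this subsection we fix $x$ and $z$ such that
\begin{equation}\label{eq:xz}
0\ne z\in Z(x),\qquad y:=x+z\in\cN,
\end{equation}
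and we set $S:=\sigma(x)$. Given $x_k\to x$ and positive numbers $r_k\to0$, define
\begin{equation}\label{eq:blow}
\varphi_k(\zeta):=r_k^{-2}\big[V(x_k+r_kS\zeta)-V(x_k)-r_kDV(x_k)\cdot S\zeta\big],\qquad\zeta\in\R^n.
\end{equation}
A subsequence converges locally uniformly to a function $\varphi$ with bounded Hessian. By \eqref{eq:slice},
\[
\Phi:=\tfrac12\Delta\varphi-f(x)\qquad\text{satisfies}\qquad0\le\Phi\le C_0\quad\text{a.e.},
\]
where $C_0$ does not depend on the sequences. For $|\zeta|<1$ put $\cG\Phi(\zeta):=\E\int_0^T\Phi(\zeta+W_t)\,dt$, where $T$ is the exit time of $\zeta+W$ from the unit ball. Recall that $\E[T]=(1-|\zeta|^2)/n$. Dynkin's formula for Brownian motion holds for functions with Lipschitz gradient, and gives
\begin{equation}\label{eq:green}
\cG\Phi(0)=\avg_\zeta\varphi(\zeta)-f(x)/n.
\end{equation}

\begin{lemma}\label{lem:hopf}
There is $\kappa_0>0$, depending on $x$ and $z$ but not on the sequences, with the following property. Suppose that $\varphi_k\to\varphi$, and that there are $z_k\to z$ and points
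\[
x_k'=x_k+r_kS\zeta_k+o(r_k),\qquad|\zeta_k|\le1,\qquad\text{with}\qquad\Lambda(x_k',z_k)=o(r_k^2).
\]
Then $\cG\Phi(0)\ge\kappa_0$.
\end{lemma}

\begin{proof}
Let $m=(x+y)/2$. By Lemma \ref{lem:geom}(1), $\delta:=2f(m)-f(x)-f(y)>0$. We may assume $\zeta_k\to\zeta_*$. Define
\begin{align*}
w_k(\zeta):=r_k^{-2}\Big[&V\big(x_k'+r_k\sigma(x)(\zeta-\zeta_k)\big)+V\big(x_k'+z_k+r_k\sigma(y)(\zeta-\zeta_k)\big)\\
&-2V\big(x_k'+\tfrac12z_k+r_k\sigma(m)(\zeta-\zeta_k)\big)\Big].
\end{align*}
As $\sigma$ is affine, the third argument is the midpoint of the first two. Hence $w_k\ge0$. Moreover,
\[
w_k(\zeta_k)=r_k^{-2}\big[\Lambda(x_k',z_k)-2\Lambda(x_k',z_k/2)\big]\le r_k^{-2}\Lambda(x_k',z_k)\to0.
\]
On each compact set we have $|D^2w_k|\le C_1$ for large $k$, where $C_1$ does not depend on the set or on the sequences. Nonnegativity then forces $Dw_k(\zeta_k)\to0$. So a subsequence converges locally uniformly to a function $w$ with bounded Hessian and
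\[
0\le w(\zeta)\le C_1|\zeta-\zeta_*|^2.
\]

The first term of $w_k$ equals $\varphi_k+o(1)$ up to an affine function, because $DV$ is locally Lipschitz. For the second term we use the upper bound in \eqref{eq:slice} at $y$, where $j$ vanishes and is upper semicontinuous. For the third we use the lower bound at $m$. In the limit,
\[
\tfrac12\Delta w\le(f(x)+\Phi)+f(y)-2f(m)=\Phi-\delta.
\]
Dynkin's formula now gives $w(\zeta)\ge\delta(1-|\zeta|^2)/n-\cG\Phi(\zeta)$ for $|\zeta|<1$. Taking $\zeta=(1-s)\zeta_*$, with $s\in(0,1)$ fixed and small, we find
\[
\sup_{|\zeta|<1}\cG\Phi(\zeta)\ge\delta s/n-C_1s^2>0.
\]
It remains to note that, among functions with $0\le\Phi\le C_0$, the convergence $\cG\Phi(0)\to0$ implies $\sup\cG\Phi\to0$. Indeed, the Green function with pole at $0$ is positive, so $\Phi\to0$ in measure on the unit ball. Hence $\Phi\to0$ in $L^{n+1}$, and $\cG$ is bounded from $L^{n+1}$ to $L^\infty$.
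\end{proof}

If $x$ is approached from $\cN$, there is a scale at which $\Phi$ is nonzero but lies below this threshold.

\begin{lemma}\label{lem:scale}
Let $x_k\in\cN$ and $x_k\to x$. There are $r_k\to0$ such that, along a subsequence, $\varphi_k\to\varphi$ and $\cG\Phi(0)=\kappa_0/2$.
\end{lemma}

\begin{proof}
The function
\[
\mu(x',r):=r^{-2}\avg_\zeta\big[V(x'+rS\zeta)-V(x')\big]-f(x)/n
\]
is continuous on $\R^d\times(0,\infty)$. Since $j(x_k)=0$, estimate \eqref{eq:slice} gives $\limsup_{r\downarrow0}\mu(x_k,r)\le C|x_k-x|$. This is less than $\kappa_0/2$ for large $k$. On the other hand, \eqref{eq:green} and Lemma \ref{lem:hopf}, applied to the constant sequences $x$ and $z$ with $\zeta_k=0$, give $\liminf_{r\downarrow0}\mu(x,r)\ge\kappa_0$. Thus, for each small fixed $r$, we have $\mu(x_k,r)>\kappa_0/2$ for large $k$. The smallest $r_k>0$ with $\mu(x_k,r_k)=\kappa_0/2$ therefore exists for large $k$ and tends to zero. Extract a convergent subsequence of $(\varphi_k)$ and use \eqref{eq:green}.
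\end{proof}

\subsection{Step c: Continuity and characterization of the optimal control}
We first restart the process shortly before a supposed jump.

\begin{lemma}\label{lem:restart}
Suppose that an optimal control jumps at a positive time with positive probability. Then there are $x,z$ satisfying \eqref{eq:xz}, points $x_k\in\cN$ with $x_k\to x$, and stopping times $\tau_k$, such that the optimal controls $v^k$ for $x_k$ satisfy
\begin{equation}\label{eq:restart}
\tau_k\to0,\qquad\xi^k_{\tau_k-}\to0,\qquad v^k_{\tau_k}\to z\qquad\text{in probability}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(X,v)$ be the given optimal pair. Choose $\eta>0$ such that the strictly positive stopping time $\tau:=\inf\{t>0\,|\,\xi_t-\xi_{t-}\ge\eta\}$ is finite with positive probability. In the Brownian filtration, $\tau$ is predictable and $\cF_\tau=\cF_{\tau-}$. Hence there are bounded stopping times $s_k<\tau$ increasing to $\tau$, and $\bigvee_k\cF_{s_k}=\cF_\tau$.

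Let $U:=(v_\tau-v_{\tau-})\mathbf 1_{\{\tau<\infty\}}$, and choose $\cF_{s_k}$-measurable variables $U_k\to U$ a.s. Put
\[
Q_k:=1\wedge\big[(\tau-s_k)+(\xi_{\tau-}-\xi_{s_k})+|v_\tau-v_{s_k}-U_k|\big],
\]
with $Q_k=1$ on $\{\tau=\infty\}$. Then $Q_k\to\mathbf 1_{\{\tau=\infty\}}$ a.s. By Hunt's lemma (dominated convergence along an increasing filtration), $\E[Q_k|\cF_{s_k}]\to0$ a.s.\ on $\{\tau<\infty\}$.

Given $\cF_{s_k}$, the shifted control is the optimal control for $X_{s_k}$, and $\tau-s_k$ is the time of its first jump of cost at least $\eta$. For almost any $\omega\in\{\tau<\infty\}$, we may therefore take $x_k=X_{s_k}(\omega)$, $x=X_{\tau-}(\omega)$ and $z=U(\omega)$. Proposition \ref{prop:verif} gives $x_k\in\cN$ and \eqref{eq:xz}.
\end{proof}

\begin{proposition}\label{prop:nojump}
Almost surely, an optimal control has no jump on $(0,\infty)$.
\end{proposition}

\begin{proof}
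Suppose the contrary. Take $x,z,x_k,\tau_k$ from Lemma \ref{lem:restart}, and $r_k,\varphi,\Phi$ from Lemma \ref{lem:scale}. Choose $\eps_k\to0$ such that the events
\[
\Omega_k:=\{\tau_k\le\eps_k,\ \xi^k_{\tau_k-}\le\eps_k,\ |v^k_{\tau_k}-z|\le\eps_k\}
\]
have probability tending to one. Let $T_k:=\inf\{t\,|\,|W_t|=r_k\}$ and
\[
\theta_k:=T_k\wedge\tau_k\wedge1\wedge\inf\{t\,|\,\xi^k_t>\eps_k\}\wedge\inf\{t\,|\,|\tX^k_t-x_k|\ge\sqrt{r_k}\}.
\]
We have $\E[T_k]=r_k^2/n$ and $\E[T_k^2]\le Cr_k^4$. On $[0,\theta_k)$, the distance from $X^k$ to $x$ is at most $|x_k-x|+\sqrt{r_k}+\eps_k/c_0$. Consequently,
\begin{equation}\label{eq:freeze}
\E\big|\tX^k_{\theta_k}-x_k-SW_{\theta_k}\big|^2=o(r_k^2),\qquad
\E\big[\tX^k_{\theta_k}-x_k\big]=b(x)\E[\theta_k]+o(r_k^2).
\end{equation}
In particular, $\P[|\tX^k_{\theta_k}-x_k|\ge\sqrt{r_k}]\le Cr_k$. Together with $\P[\Omega_k]\to1$, this gives
\begin{equation}\label{eq:theta}
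\P[\theta_k=T_k\wedge\tau_k]\to1.
\end{equation}

The remainder $R_k(\alpha):=V(x_k+\alpha)-V(x_k)-DV(x_k)\cdot\alpha$ satisfies
\begin{equation}\label{eq:remainder}
|R_k(\alpha)-R_k(\alpha')|\le C(|\alpha|+|\alpha'|)\,|\alpha-\alpha'|\qquad\text{for }|\alpha|,|\alpha'|\le1.
\end{equation}
By \eqref{eq:freeze} and the Cauchy--Schwarz inequality,
\[
\E\big[R_k(\tX^k_{\theta_k}-x_k)\big]=r_k^2\,\E\big[\varphi(W_{\theta_k}/r_k)\big]+o(r_k^2).
\]
The right side of \eqref{eq:key}, for the initial state $x_k$ and the time $\theta_k$, is therefore
\[
f(x)\E[\theta_k]-r_k^2\,\E\big[\varphi(W_{\theta_k}/r_k)\big]+o(r_k^2)
=-\E\int_0^{\theta_k}\Phi(W_t/r_k)\,dt+o(r_k^2).
\]
Since $\Lambda$ and $\Phi$ are nonnegative, we conclude that
\begin{equation}\label{eq:both}
\E\big[\Lambda(\tX^k_{\theta_k},v^k_{\theta_k})\big]=o(r_k^2),\qquad
\E\int_0^{\theta_k}\Phi(W_t/r_k)\,dt=o(r_k^2).
\end{equation}

Suppose that $\P[\theta_k=\tau_k]$ stays away from zero along a subsequence. By \eqref{eq:freeze}, \eqref{eq:both} and Markov's inequality, we can select outcomes in $\Omega_k\cap\{\theta_k=\tau_k\}$ at which
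\[
x_k':=\tX^k_{\theta_k},\qquad z_k:=v^k_{\theta_k},\qquad\zeta_k:=W_{\theta_k}/r_k
\]
satisfy the hypotheses of Lemma \ref{lem:hopf}. This contradicts $\cG\Phi(0)=\kappa_0/2$.

Hence \eqref{eq:theta} gives $\P[\theta_k<T_k]\to0$. By Brownian scaling and \eqref{eq:both},
\[
\frac{\kappa_0}2=r_k^{-2}\,\E\int_0^{T_k}\Phi(W_t/r_k)\,dt\le o(1)+C_0r_k^{-2}\,\E[T_k^2]^{1/2}\,\P[\theta_k<T_k]^{1/2}\to0,
\]
which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Claims \ref{c:in} and \ref{c:out}]
Let $x\in\cN$. By Lemma \ref{lem:geom}(3) and Proposition \ref{prop:nojump}, the optimal control is continuous and starts at zero. By Proposition \ref{prop:verif}, the state remains in $\cN\subset\clW$, and $\gamma_t\in\Gamma(X_t)$ for $d\xi$-a.e.\ $t$. At those times $X_t\in\partial\cW$, because $\Gamma$ is empty on $\cW$. So the optimal control solves the Skorokhod problem. Conversely, every solution is optimal by Proposition \ref{prop:verif}, and the optimal control is unique. Claim \ref{c:out} now follows from Lemma \ref{lem:geom}(3).
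\end{proof}

\section{Proof of Theorem \ref{thm:main} for a smooth gradient constraint}\label{sec:smooth}

We prove Claim \ref{c:smooth} by contradiction. Throughout this section, $x\in\clW\setminus\cN$ is fixed and $g$ is $C^3$ near $\bar q:=DV(x)$. Thus $g(\bar q)=1$. For $q$ near $\bar q$, the unique maximizer in the definition of $g(q)$ is $-Dg(q)$, and $c(-Dg(q))=1$. Set
\[
y:=\pi(x),\qquad\ell:=j(x)>0,\qquad\nu:=Dg(\bar q),\qquad u:=1-g(DV)\ge0.
\]
By Lemma \ref{lem:geom}, $x=y+\ell\nu$ and $DV=\bar q$ on $[y,x]$. Near this segment, an optimal control starting in $\cN$ satisfies $dv=-Dg(DV(X))\,d\xi$.

The function $\Lambda(\cdot,-\ell\nu)$ is nonnegative, has a locally Lipschitz gradient, and vanishes at $x$. Since $g(q)\ge\nu\cdot q$ for all $q$ and $V$ is convex, we get
\begin{equation}\label{eq:quad}
u(x')\le1-\nu\cdot DV(x')\le\Lambda(x',-\ell\nu)/\ell\le C|x'-x|^2\qquad\text{for $x'$ near $x$}.
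\end{equation}

\subsection{Preliminary lemmas}
An optimal trajectory that starts near $x$ must leave quickly.

\begin{lemma}\label{lem:time}
For every $\eta\in(0,\ell)$ there are $r,C>0$ with the following property. Let $X$ be the optimal trajectory from $x'\in\cN\cap B_r(x)$, let $Y:=X^{y;0}$, and let
\[
\theta:=\inf\{t\,|\,\dist(X_t,[y+\eta\nu,x])\ge r\ \text{ or }\ |Y_t-y|\ge r\}.
\]
Then $\E[\theta]\le C|x'-x|^2$.
\end{lemma}

\begin{proof}
Put $\bar X=(X+Y)/2$ and $w_t=V(X_t)+V(Y_t)-2V(\bar X_t)\ge0$. The volatility of $\bar X$ is $\sigma(\bar X)$. Apply It\^o's formula with $V^\eps$ in place of $V$, and let $\eps\to0$. By \eqref{eq:moll} and $X_t\in\cN$, the upper limit of the coefficient of $dt$ is at most
\[
f(X)+f(Y)-2f(\bar X)+Cj(Y)+b(X)\cdot\big(DV(X)-DV(\bar X)\big)+b(Y)\cdot\big(DV(Y)-DV(\bar X)\big).
\]
On $[y,x]$, the function $f$ is strictly concave and $DV$ is constant. Also $j(y)=0$. So, if $r$ is small, this expression is at most some $-\delta<0$ before $\theta$. The coefficient of $d\xi$ tends to $-1-DV(\bar X)\cdot\gamma\le0$. The stochastic integrands are bounded before $\theta$. Hence $\delta\,\E[t\wedge\theta]\le w_0$ for all $t$.

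As a function of $x'$, the quantity $w_0$ is nonnegative, has a locally Lipschitz gradient, and vanishes at $x$. Thus $w_0\le C|x'-x|^2$.
\end{proof}

At points near $x$ where $DV$ is differentiable, write $\nu'=Dg(DV)$ and define
\[
G:=\nu'\cdot\big(Dh+(Db)^\top DV-\rho DV\big)+\tr\big((\partial_{\nu'}\sigma)^\top D^2V\,\sigma\big)-\tfrac12\tr\big(\sigma^\top D^2V\,D^2g(DV)\,D^2V\,\sigma\big).
\]
Formally, $\cL u=G$ in $\cW$. The last term comes from the curvature of the constraint and is nonpositive. The next lemma shows that $G$ is nevertheless positive.

\begin{lemma}\label{lem:G}
There are $r,\delta_0>0$ such that $G\ge\delta_0$ at all points of $\cW\cap B_r(x)$ at which $DV$ is differentiable.
\end{lemma}

\begin{proof}
Let $x_k\to x$ be such points, with $D^2V(x_k)\to M$. It suffices to show that $\lim_kG(x_k)>0$. Write
\[
S=\sigma(x),\qquad\Sigma=\partial_\nu\sigma,\qquad S_0=\sigma(y)=S-\ell\Sigma,\qquad A=D^2g(\bar q).
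\]
The matrix $M$ is positive semidefinite, and Lemma \ref{lem:hjb} gives $\tr(S^\top MS)=2f(x)$. Let $(X,v)$ be the optimal pair for $x_k$; we omit its index $k$.

\smallskip\noindent\emph{Step 1: the state reaches $y$ in vanishing time.} Let $t_k=|x_k-x|$ and
\[
\tau_k:=t_k\wedge\inf\{t\,|\,\xi_t\ge\ell\ \text{ or }\ |\tX_t-x_k|\ge t_k^{1/4}\}.
\]
As long as $X$ is near $[y,x]$,
\[
X_t-(x-\nu\xi_t)=\tX_t-x-\int_0^t\big(Dg(DV(X_s))-\nu\big)\,d\xi_s.
\]
The field $Dg(DV)$ is Lipschitz near $[y,x]$ and equals $\nu$ on it. For large $k$, Gronwall's lemma with respect to the continuous process $\xi$ gives
\begin{equation}\label{eq:tube}
\sup_{t\le\tau_k}|X_t-(x-\nu\xi_t)|\le Ct_k^{1/4}.
\end{equation}
In particular, the coefficients of $\tX$ are bounded up to $\tau_k$, and $\P[|\tX_{\tau_k}-x_k|\ge t_k^{1/4}]\le Ct_k^{1/2}$.

Fix $\eta\in(0,\ell)$, and take $r,Y,\theta$ from Lemma \ref{lem:time}. For large $k$, \eqref{eq:tube} implies
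\[
\P[\tau_k=t_k,\ \xi_{\tau_k}\le\ell-\eta]\le\P[\theta\ge t_k]+\P\Big[\sup_{t\le t_k}|Y_t-y|\ge r\Big]\to0,
\]
because $\E[\theta]\le Ct_k^2$. Therefore $\xi_{\tau_k}\to\ell$ and $X_{\tau_k}\to y$ in probability. Both sequences are bounded.

\smallskip\noindent\emph{Step 2: perturbing the direction of the control.} For a unit vector $\zeta\in\R^n$ put
\[
q:=MS\zeta,\qquad\alpha:=S_0\zeta+\ell Aq.
\]
For small $\eps>0$, let $X^\pm$ start at $x_k\pm\eps\alpha$ and be controlled on $[0,\tau_k]$ by
\[
dv^\pm_t=-Dg\big(DV(X_t)\pm\eps q\big)\,d\xi_t.
\]
These controls have the same cost process $\xi$ as $v$. On $[0,\tau_k]$ they satisfy $|v^\pm-v|\le C\eps$ and $|v^++v^--2v|\le C\eps^2$. Put $\delta^\pm=X^\pm-X$. Since $\sigma$ is affine and $Db$ is Lipschitz, the Burkholder--Davis--Gundy and Gronwall inequalities give, for every finite $s\ge2$,
\[
\Big\|\sup_{t\le\tau_k}|\delta_t^\pm|\Big\|_{L^s}\le C_s\eps,\qquad
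\Big\|\sup_{t\le\tau_k}|\delta_t^++\delta_t^-|\Big\|_{L^s}\le C_s\eps^2.
\]
As $\tau_k\le t_k$, the drift and the stochastic integral contribute $O(\eps\sqrt{t_k})$ to $\delta^\pm_{\tau_k}$, and $O(\eps^2\sqrt{t_k})$ to $\delta^+_{\tau_k}+\delta^-_{\tau_k}$.

For the rest of this step, $o(1)$ denotes a quantity that tends to zero in every $L^s$, uniformly in $\zeta$, when first $\eps\to0$ and then $k\to\infty$. Step 1 and Taylor's formula for $Dg$ yield
\[
\delta^\pm_{\tau_k}=\pm\eps S_0\zeta+\eps\,o(1),\qquad
\delta^+_{\tau_k}+\delta^-_{\tau_k}=-\eps^2\ell\,D^3g(\bar q)[q,q]+\eps^2o(1).
\]
Since $D^2g$ is homogeneous of degree $-1$, we have $\bar q\cdot D^3g(\bar q)[q,q]=-q\cdot Aq$. Separate the linear part of $V$ at $X_{\tau_k}$ and estimate the remainder as in \eqref{eq:remainder}, using the polynomial bound on $D^2V$. At time $\tau_k$ we get
\[
V(X^+)+V(X^-)-2V(X)=V(X+\eps S_0\zeta)+V(X-\eps S_0\zeta)-2V(X)+\eps^2\ell\,q\cdot Aq+\eps^2o(1).
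\]
Recall that $X_{\tau_k}\to y$ and $j(y)=0$. By \eqref{eq:slice} at $y$, the average over $\zeta$ of the second difference on the right is at most $2\eps^2f(y)/n+\eps^2o(1)$.

Now apply Proposition \ref{prop:basic}(3) at $\tau_k$, as an inequality for $X^\pm$ and as an equality for $X$. The costs of control cancel. The second difference of the running costs has expectation $O(\eps^2t_k)$. Divide by $\eps^2$, average over $\zeta$, and let $\eps\to0$ and then $k\to\infty$. The result is
\begin{equation}\label{eq:ric}
\avg_\zeta\,\alpha\cdot M\alpha\le\frac2nf(y)+\ell\avg_\zeta\,q\cdot Aq.
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.} We have $\alpha=S\zeta+\ell(Aq-\Sigma\zeta)$. Since $M\ge0$,
\[
\alpha\cdot M\alpha\ge S\zeta\cdot MS\zeta+2\ell\,q\cdot(Aq-\Sigma\zeta).
\]
Inserting this in \eqref{eq:ric} gives
\[
\tr(\Sigma^\top MS)-\tfrac12\tr(S^\top MAMS)\ge\frac{f(x)-f(y)}\ell.
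\]
The function $\psi(s):=f(y+s\nu)$ is strictly concave on $[0,\ell]$. As $DV=\bar q$ on the segment, the first term of $G(x_k)$ tends to $-\psi'(\ell-)$. Hence
\[
\lim_kG(x_k)\ge\frac{\psi(\ell)-\psi(0)}\ell-\psi'(\ell-)>0.\qedhere
\]
\end{proof}

Because the noise may be degenerate, the identity $\cL u=G$ needs some care.

\begin{lemma}\label{lem:sub}
Let $r$ be small and $\mathcal U:=\cW\cap B_r(x)$. For a.e.\ $x'\in\mathcal U$, and every bounded stopping time $\theta$ not exceeding the exit time of $X^{x';0}$ from $\mathcal U$,
\[
u(x')+\delta_0\,\E[\theta]\le\E\big[u(X^{x';0}_\theta)\big].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:hjb}, $\frac12\tr(aD^2V)=f$ a.e.\ in $\mathcal U$. On a compact subset of $\mathcal U$, for small $\eps$, it follows that
\[
\tfrac12\tr(aD^2V^\eps_{x_i})(x')=(f_{x_i}*\chi_\eps)(x')+\frac12\int\tr\big[(a(x')-a(x'-z))D^2V(x'-z)\big]\,\partial_i\chi_\eps(z)\,dz.
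\]
The right side is bounded uniformly in $\eps$. At Lebesgue points of $D^2V$ and $Df$, it converges to $f_{x_i}-\frac12\tr(a_{x_i}D^2V)$. By the definition of $f$,
\[
\cL V^\eps_{x_i}\to\rho V_{x_i}-h_{x_i}-b_{x_i}\cdot DV-\tr(\sigma_{x_i}^\top D^2V\sigma)\qquad\text{a.e.\ in }\mathcal U.
\]
The chain rule then shows that $\cL(1-g(DV^\eps))\to G\ge\delta_0$ outside a null set $\mathcal Z\subset\mathcal U$, with locally uniform bounds.

The coefficients $b$ and $\sigma$ have bounded Lipschitz derivatives. Hence $x'\mapsto X^{x';0}_t$ has a version which is a $C^1$ diffeomorphism for every $t$, almost surely \cite[Section 4.6]{Kun}. The preimages of $\mathcal Z$ under these maps are null. By Fubini's theorem, for a.e.\ $x'$ the process $X^{x';0}$ spends no time in $\mathcal Z$. For such $x'$, apply Dynkin's formula to $1-g(DV^\eps)$ up to $\theta$ or the exit from a compact subset of $\mathcal U$, whichever comes first. Let $\eps\to0$, and then exhaust $\mathcal U$.
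\end{proof}

\subsection{Proof of Claim \ref{c:smooth}}
Fix $r$ so small that \eqref{eq:quad}, Lemma \ref{lem:sub}, and Lemma \ref{lem:time} with $\eta=\ell/2$ apply. Call $x'\in\mathcal U$ \emph{good} if the conclusion of Lemma \ref{lem:sub} holds at $x'$. Good points are dense in $\mathcal U$. The optimal trajectory $X$ from $x'\in\mathcal U$ is uncontrolled until its exit time $\tau$ from $\cW$, and $u(X_\tau)=0$ on $\{\tau<\infty\}$.

We first improve \eqref{eq:quad}. Let $x'$ be good, with $|x'-x|<r/2$. With $Y$ as in Lemma \ref{lem:time}, put
\[
H_t:=|X_t-x|+|Y_t-y|+\sqrt t,\qquad\theta_R:=\tau\wedge\inf\{t\,|\,H_t\ge R\},\qquad H^*:=\sup_{t\le\theta_r}H_t.
\]
Since $\theta_r\le r^2$, Doob's inequality and Lemma \ref{lem:time} give
\[
\E[(H^*)^2]\le C\big(|x'-x|^2+\E[\theta_r]\big)\le C|x'-x|^2.
\]
For $|x'-x|<R\le r$, Lemma \ref{lem:sub} and \eqref{eq:quad} give
\[
u(x')\le\E[u(X_{\theta_R})]\le CR^2\,\P[H^*\ge R].
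\]
Sum over the radii $R=2^{-i}r$ in this range. The sum of the right sides is at most $C\,\E[(H^*)^2]$, so
\[
u(x')\le\frac{C|x'-x|^2}{\log(r/|x'-x|)}.
\]
The function $u$ is continuous and vanishes outside $\cW$. Therefore
\begin{equation}\label{eq:small}
\omega(R):=R^{-2}\sup_{B_R(x)}u\to0\qquad\text{as }R\downarrow0.
\end{equation}

Now let $R<r$. Since $x\in\clW$, there is a good point $x'\in B_{R/2}(x)$. Let $\theta>0$ be the exit time of $X^{x';0}$ from $\cW\cap B_R(x)$. Lemma \ref{lem:sub}, applied to $t\wedge\theta$ with $t\to\infty$, shows that $\E[\theta]<\infty$ and
\[
\delta_0\E[\theta]\le\omega(R)R^2\,\P\big[|X^{x';0}_\theta-x|=R\big]\le4\omega(R)\,\E|X^{x';0}_\theta-x'|^2\le C\omega(R)\,\E[\theta].
\]
Thus $\omega(R)\ge\delta_0/C$, contradicting \eqref{eq:small}. This proves the first assertion of Claim \ref{c:smooth}.

Finally, let $g$ be $C^3$ on $\{g>0\}$. As $g(DV)=1$ on $\partial\cW$, we obtain $\cN=\clW$. Let $x_k$ converge to any point $x_\infty$. The sequence $\pi(x_k)$ is bounded, and its limit points lie in $\cN\cap(x_\infty+Z(x_\infty))$, because $\cN$ and $\{\Lambda=0\}$ are closed. Hence $\pi(x_k)\to\pi(x_\infty)$.\qed

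\section{Comments, extensions and examples}\label{sec:examples}

\subsection{A norm for which $\cN$ is not closed}\label{sec:counter}
We prove Claim \ref{c:counter}. Let $(a_k)_{k\ge1}$ be dense in the unit circle, and let $c$ be the norm dual to
\[
g(q)=\sum_{k\ge1}2^{-k}|a_k\cdot q|.
\]
The corners of $K:=\{g\le1\}$ are dense in $\partial K$. In this example $f=\rho V-|x|^2$, and $V$ is Lipschitz. By Lemma \ref{lem:hjb} and convexity, $f\ge0$ on $\cW$, so $\cW$ is bounded. Hence
\begin{equation}\label{eq:coercive}
V(x)=V(\pi(x))+c(x-\pi(x))\ge c(x)-C.
\end{equation}
If $g(q)<1$, the function $V(x)-q\cdot x$ therefore attains its minimum. By compactness, $DV(\clW)=K$.

Suppose that $\cN=\clW$. We claim that $DV$ is injective on $\clW$. If two distinct points $x,y\in\cN$ have the same gradient, then $V$ is affine on $[x,y]$ and $f$ is strictly concave there. The function
\[
w(\zeta)=V(x+\zeta)+V(y+\zeta)-2V\big(\tfrac{x+y}2+\zeta\big)
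\]
is nonnegative and vanishes at $0$. By \eqref{eq:slice}, $\Delta w\le-\delta<0$ near $0$, which is impossible. So $DV:\clW\to K$ is a homeomorphism, and it maps $\partial\cW$ onto $\partial K$.

Let $y\in\partial\cW$ be such that $q=DV(y)$ is a corner. The convex cone $\{z\,|\,q\cdot z=c(z)\}$ has nonempty interior. For $z$ in this cone,
\[
V(y)+q\cdot z\le V(y+z)\le V(y)+c(z)=V(y)+q\cdot z.
\]
Thus $V$ is affine on an open set with $y$ in its closure, and Lemma \ref{lem:hjb} gives $f(y)\le0$. By density, $f\le0$ on all of $\partial\cW$.

Now let $x\notin\clW$ and $y=\pi(x)\in\partial\cW$. From $\Lambda(x+\zeta,y-x)\ge0=\Lambda(x,y-x)$ we get
\[
V(x+\zeta)-V(x)\le V(y+\zeta)-V(y)\qquad\text{for all }\zeta.
\]
Average over small circles and use \eqref{eq:slice} at $y$. This gives $\frac12\Delta V(x)\le f(y)\le0$ whenever $DV$ is differentiable at $x$. By convexity, $D^2V=0$ a.e.\ outside $\clW$. So $V$ is affine outside a large disc, which contradicts \eqref{eq:coercive}.\qed

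\subsection{Some remarks}

\begin{remark}[Larger filtrations]\label{rem:filtration}
Nothing changes if controls are adapted to a larger filtration in which $W$ is a Brownian motion. For such a control $v$ of finite cost, $\hat v_t:=\E[v_t|\cF_\infty]$ is adapted to $(\cF_t)$. The first $d_0$ coordinates of $X^{x;\hat v}_t$ equal those of $\E[X_t^{x;v}|\cF_\infty]$. The others are no larger, by Jensen's inequality and the comparison theorem. Hence $J(x;\hat v)\le J(x;v)$, and the value is the same. The uniqueness proof in Appendix \ref{app} and the sufficiency part of Proposition \ref{prop:verif} do not use the Brownian filtration. So the optimal control and the solution of the Skorokhod problem are also the same.
\end{remark}

\begin{remark}[Polyhedral constraints]
Suppose that $g$ is a maximum of finitely many linear functions, as for $c(z)=\sum_i|z_i|$. Claims \ref{c:in} and \ref{c:out} apply, corners included. By Claim \ref{c:smooth}, at least two constraints are active at any point of $\clW\setminus\cN$. We do not know whether this set is always empty in the polyhedral case.
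\end{remark}

\subsection{Examples}

\begin{example}[The model of \cite{DF}]
Let $c(z)=|z_1|$ on $\R e_1$ and $c=\infty$ elsewhere. Then $g(q)=|q_1|$ is smooth where it is positive. After a constant is added to $h$, the hypotheses of the main theorem of \cite{DF} imply Assumption \ref{ass} with $d_0=1$, for both constant and linear volatility. In the linear case, their waiting region is the part of $\cW$ in the open positive orthant. Theorem \ref{thm:main} shows that their solution of the modified Skorokhod problem is continuous. It also shows that their conditions $b^i_{x_1},\,b^i_{x_1x_i},\,h_{x_1x_i}\le0$ are not needed for the characterization on $\R^d$. Monotone controls and asymmetric costs are covered in the same way.
\end{example}

\begin{example}[The Euclidean cost]
Let $b=0$, $\sigma=I$ and $c(z)=|z|$, as in \cite{Kruk,SS}, and let $h$ satisfy Condition \ref{a:h}. For every $d$, every $\rho>0$ and every $x\in\clW$, there is a unique strong Brownian motion in $\clW$ that starts at $x$, has continuous paths, and is reflected in the direction $-DV$. It is the optimal trajectory.
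\end{example}

\begin{example}[Linear-quadratic problems]
Let $b$ and $\sigma$ be arbitrary affine maps, and let $E$ be any subspace. Let $h$ be a nonnegative quadratic form that is positive definite on $E$, and let $c(z)=|z|$ on $E$ and $c=\infty$ elsewhere. Then $g(q)=|\Pi q|$. If $\rho>4L_b+6L_\sigma^2$, the optimal control for $x\in\clW$ is the unique solution of the classical Skorokhod problem in $\clW$, with direction of reflection $-\Pi DV$. The noise may be degenerate, as in \cite{FFS}, and no relation between the drift matrix and $h$ is required.
\end{example}

\appendix
\section{Proof of Proposition \ref{prop:basic}}\label{app}

\noindent\emph{Step 1: convexity.} The first $d_0$ coordinates of $X^{x;v}$ are affine in $(x,v)$. For $i>d_0$, the convexity of $b^i$ and the comparison theorem for scalar equations show that the $i$-th coordinate is convex in $(x,v)$. It is also nondecreasing in $x_i$, and no other coordinate depends on $x_i$. Since $h$ is convex with $h_{x_i}\ge0$, and $c$ is convex, $J$ is jointly convex and nondecreasing in $x_i$. Hence $V$ is convex and nondecreasing in $x_i$.

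\smallskip\noindent\emph{Step 2: estimates.} Let $\|\cdot\|_s$ be the norm of $L^s(\P\otimes e^{-\rho t}dt)$, and put $\lambda_s=L_b+(s-1)L_\sigma^2/2$. Condition \ref{a:rho} reads $\rho>2p\lambda_{2p}$. Suppose that a continuous It\^o process $U$ has drift bounded by $L_b|U|+\beta$ and volatility bounded by $L_\sigma|U|+\beta$, for a process $\beta\ge0$. For $s\in[2,2p]$ and $\eps>0$, the drift of $|U|^s$ is then at most $(s\lambda_s+\eps)|U|^s+C_\eps\beta^s$. Hence
\begin{equation}\label{eq:U}
\|U\|_s\le C(|U_0|+\|\beta\|_s).
\end{equation}
Taking $U=X^{x;0}$ gives $V(x)\le C(1+|x|^p)$. The process $U=(I-\Pi)X^{x;v}$ has no control term. Applying \eqref{eq:U} to it, and using the coercivity of $h$, gives
\begin{equation}\label{eq:mom}
\|X^{x;v}\|_p^p\le C\big(1+|x|^p+J(x;v)\big).
\end{equation}
For $|z|\le1$, let $X=X^{x;v}$ and $\delta^\pm=X^{x\pm z;v}-X$. Apply \eqref{eq:U} to $\delta^\pm$ with $\beta=0$, and then to $\delta^++\delta^-$ with $\beta=C(|\delta^+|^2+|\delta^-|^2)$. We obtain
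\begin{equation}\label{eq:diff}
\|\delta^\pm\|_{2p}\le C|z|,\qquad\|\delta^++\delta^-\|_p\le C|z|^2.
\end{equation}
Taylor's formula gives
\[
h(X+\delta^+)+h(X+\delta^-)-2h(X)\le C(1+|X|)^{p-1}|\delta^++\delta^-|+C\sum_\pm(1+|X|+|\delta^\pm|)^{p-2}|\delta^\pm|^2.
\]
Use H\"older's inequality, and let $v$ run through a minimizing sequence for $x$. This yields
\[
V(x+z)+V(x-z)-2V(x)\le C(1+|x|^p)|z|^2.
\]
Together with Step 1, this proves (1).

\smallskip\noindent\emph{Step 3: existence.} By \eqref{eq:mom} and \eqref{eq:sde}, a minimizing sequence of controls is bounded in $L^2(\Omega\times[0,T])$ for every $T$. By Mazur's lemma and Step 1, we may choose it to converge in these spaces and almost everywhere. By Gronwall's lemma, the states converge in the same spaces. Fatou's lemma gives $\liminf_k\int e^{-\rho t}d\xi^k_t<\infty$ a.s. By Helly's theorem, the limit of the controls has a c\`adl\`ag version $v$ of locally bounded variation. It is adapted because the filtration is right-continuous. The functional $\int e^{-\rho t}c(dv)$ is lower semicontinuous under vague convergence, as $c$ is sublinear, nonnegative and lower semicontinuous. Another use of Fatou's lemma shows that $v$ is optimal.

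\smallskip\noindent\emph{Step 4: uniqueness.} Let $v,v'$ be optimal for $x$, with states $X,X'$, and put $\delta=X'-X$. Since $(v+v')/2$ cannot do better, Step 1 shows that $h$ is affine on $[X_t,X_t']$ for $\P\otimes dt$-a.e.\ $(\omega,t)$. Hence $D^2h(X_t)\delta_t=0$ a.e. The matrix $D^2h$ is locally uniformly positive definite on $E$. Therefore
\[
|\Pi\delta_t|\le C_R|(I-\Pi)\delta_t|\qquad\text{a.e.\ on }\{|X_t|\le R\}.
\]
The process $(I-\Pi)\delta$ starts at zero and has no control term. By Gronwall's lemma, it vanishes until $X$ leaves $B_R$. Letting $R\to\infty$ and using right-continuity, we get $X=X'$, and so $v=v'$. This proves (2).

\smallskip\noindent\emph{Step 5: dynamic programming.} By \eqref{eq:mom} and \eqref{eq:diff}, if $J(x;v)<\infty$ and $|z|\le1$, then
\[
|J(x+z;v)-J(x;v)|\le C\big(1+|x|^p+J(x;v)\big)|z|.
\]
Given $\eps>0$, there is thus a countable Borel partition of $\R^d$ such that a single control is $\eps$-optimal on each cell. Let $\tau$ be bounded. Follow $v$ on $[0,\tau]$, and then use the control of the cell containing $X^{x;v}_\tau$, driven by $W_{\tau+\cdot}-W_\tau$. Merging the two jumps at $\tau$ does not increase the cost, since $c$ is subadditive. Hence $V(x)\le\E[N^{x;v}_\tau]+\eps$.

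Conversely, given $\cF_\tau$, the process $v_{\tau+\cdot}-v_\tau$ is a control for the shifted Brownian motion. So $J(x;v)\ge\E[N_\tau^{x;v}]$. If $J(x;v)$ is finite, equality holds only when the shifted control is a.s.\ optimal for $X^{x;v}_\tau$. For an optimal $v$, the two inequalities force equality. An unbounded $\tau$ is handled by considering $\tau\wedge k$ for $k\in\mathbb N$. This proves (3).\qed

\begin{thebibliography}{99}

\bibitem{BK} M.~Boryc and {\L}.~Kruk, \emph{Characterization of the optimal policy for a multidimensional parabolic singular stochastic control problem}, SIAM J. Control Optim., 54 (2016), pp.~1657--1677.

\bibitem{BR} A.~Budhiraja and K.~Ross, \emph{Optimal stopping and free boundary characterizations for some Brownian control problems}, Ann. Appl. Probab., 18 (2008), pp.~2367--2391.

\bibitem{Caf} L.~A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl., 4 (1998), pp.~383--402.

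\bibitem{CCF} A.~Calvia, F.~Cannerozzi, and G.~Ferrari, \emph{Optimal policy characterization for a class of multi-dimensional ergodic singular stochastic control problems}, arXiv:2510.11158 (2025).

\bibitem{CQ} X.~Chen and S.~Qian, \emph{Regularity of the value function in multi-asset portfolio selection with proportional transaction costs}, arXiv:2609.23028 (2026).

\bibitem{CH} M.~B. Chiarolla and U.~G. Haussmann, \emph{Controlling inflation: the infinite horizon case}, Appl. Math. Optim., 41 (2000), pp.~25--50.

\bibitem{DeA} T.~De~Angelis, \emph{A note on the continuity of free-boundaries in finite-horizon optimal stopping problems for one-dimensional diffusions}, SIAM J. Control Optim., 53 (2015), pp.~167--184.

\bibitem{DF} J.~Dianetti and G.~Ferrari, \emph{Multidimensional singular control and related Skorokhod problem: sufficient conditions for the characterization of optimal controls}, Stochastic Process. Appl., 162 (2023), pp.~547--592.

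\bibitem{DI} P.~Dupuis and H.~Ishii, \emph{SDEs with oblique reflection on nonsmooth domains}, Ann. Probab., 21 (1993), pp.~554--580.

\bibitem{FFS} S.~Federico, G.~Ferrari, and P.~Schuhmann, \emph{A singular stochastic control problem with interconnected dynamics}, SIAM J. Control Optim., 58 (2020), pp.~2821--2853.

\bibitem{FS} W.~H. Fleming and H.~M. Soner, \emph{Controlled Markov Processes and Viscosity Solutions}, 2nd ed., Springer, 2006.

\bibitem{Kruk} {\L}.~Kruk, \emph{Optimal policies for $n$-dimensional singular stochastic control problems. Part I: The Skorokhod problem}, SIAM J. Control Optim., 38 (2000), pp.~1603--1622.

\bibitem{Kun} H.~Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LS} P.-L. Lions and A.-S. Sznitman, \emph{Stochastic differential equations with reflecting boundary conditions}, Comm. Pure Appl. Math., 37 (1984), pp.~511--537.

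\bibitem{MT} J.~L. Menaldi and M.~I. Taksar, \emph{Optimal correction problem of a multidimensional stochastic system}, Automatica, 25 (1989), pp.~223--232.

\bibitem{Pes} G.~Peskir, \emph{Continuity of the optimal stopping boundary for two-dimensional diffusions}, Ann. Appl. Probab., 29 (2019), pp.~505--530.

\bibitem{ShS} S.~E. Shreve and H.~M. Soner, \emph{A free boundary problem related to singular stochastic control}, in Applied Stochastic Analysis, Stochastics Monographs 5, Gordon and Breach, 1991.

\bibitem{SS} H.~M. Soner and S.~E. Shreve, \emph{Regularity of the value function for a two-dimensional singular stochastic control problem}, SIAM J. Control Optim., 27 (1989), pp.~876--907.

\bibitem{WCM} S.~A. Williams, P.-L. Chow, and J.-L. Menaldi, \emph{Regularity of the free boundary in singular stochastic control}, J. Differential Equations, 111 (1994), pp.~175--201.

\end{thebibliography}
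\end{document}
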